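\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\hW}{\widehat W}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ind}{ind}

\title{Circle Actions on Liouville Domains and the Weinstein Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Weinstein conjecture and the almost existence theorem for compact hypersurfaces in any Liouville manifold with a nontrivial circle action. The hypersurface need not have any symmetry. The action may have fixed points and contractible orbits, and its moment map may change sign. In particular, both results hold in every smooth affine variety with a nontrivial $\C^*$-action. They follow from a sharp inequality: the Hofer--Zehnder capacity of a Liouville domain with a nontrivial circle action is at most the oscillation of the moment map. The proof compares a product formula for two counts of Floer planes with an equivariant vanishing theorem for one of them.
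\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Floer equation of an autonomous Hamiltonian is invariant under rotation of the cylinder. Floer \cite{Fl} used this symmetry in his work on the Arnold conjecture: solutions that are moved by the rotation do not contribute to a zero-dimensional count. Zhou \cite{Zh} developed quotients of polyfolds to make arguments of this kind available in general. He distinguishes two sources of symmetry, the target manifold and the domain curve, and he shows that the difficulty for $S^1$-equivariant transversality lies at the fixed solutions.

This paper applies the two kinds of symmetry together to the existence problem for periodic orbits on an energy level. The Weinstein conjecture \cite{We} asserts that every compact hypersurface of contact type carries a closed characteristic. It is a theorem of Viterbo in $\R^{2n}$ \cite{Vi} and of Taubes for hypersurfaces of dimension three \cite{Ta}. In higher dimensions it is known only under additional hypotheses. We show that in a Liouville manifold, a single circle action on the ambient space is enough.

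\subsection{Main result}
A \emph{Liouville domain} is a compact connected symplectic manifold $(W,\omega)$ such that $\omega$ has a primitive $\lambda$ whose Liouville vector field points outward along $\partial W$. Let $S^1=\R/\Z$ act symplectically on $W$. After averaging we may assume that $\lambda$ is invariant, so the action has a moment map $\mu$. We write $\osc\mu:=\max_W\mu-\min_W\mu$.

\begin{theorem}\label{thm:main}
Let $W$ be a Liouville domain with a nontrivial symplectic circle action and moment map $\mu$. Let $F:W\to(-\infty,0]$ be a smooth function that vanishes near $\partial W$ and satisfies $\min F<-\osc\mu$. Then the Hamiltonian flow of $F$ has a nonconstant periodic orbit of period at most $1$. This orbit can be chosen to be contractible, or freely homotopic to an orbit of the action or of the inverse action. In particular,
\begin{equation}\label{eqn:main}
c_{\mathrm{HZ}}(W)\le \max_W\mu-\min_W\mu .
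\end{equation}
\end{theorem}

Here $c_{\mathrm{HZ}}$ is the Hofer--Zehnder capacity \cite{HZ}. It is the supremum of $-\min F$ over the functions $F\le0$ that vanish near the boundary, attain their minimum on an open set, and have no nonconstant periodic orbit of period at most $1$. Equality holds in \eqref{eqn:main} for an ellipsoid with the rotation of its shortest axis. It also holds for an annulus in $T^*S^1$.

Inequality \eqref{eqn:main} was known for actions whose orbits are not contractible, by work of Irie \cite{Ir1}; his theorem even allows the action to be defined only on an open subset. See also \cite{Ma} for free actions and \cite{Ir2} for cotangent bundles. These results do not apply when the action has a fixed point. Another known case is that of actions that are positive along the boundary. These force symplectic cohomology to vanish, see \cite{Ri2,CHK}, and the related existence theorem for positive loops of contactomorphisms in \cite{AFM}. Positivity excludes, for example, every cotangent lift. For closed manifolds, McDuff proved that a Hamiltonian circle action implies uniruledness \cite{Mc}, and Hwang and Suh computed $c_{\mathrm{HZ}}$ for a class of semifree actions on Fano manifolds \cite{HS}. Theorem \ref{thm:main} makes no assumption on the orbits, the fixed points, the sign of $\mu$ or the first Chern class.

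\subsection{Applications}
\subsubsection{The Weinstein conjecture}
We call a symplectic manifold $V$ \emph{symmetric Liouville} if every compact subset lies in the interior of a Liouville domain $W\subset V$ that carries a nontrivial symplectic circle action. The completion of a domain as in Theorem \ref{thm:main} is an example.

\begin{theorem}\label{thm:weinstein}
Suppose that $V$, or a finite cover of $V$, is symmetric Liouville.
\begin{enumerate}
\item Every compact hypersurface of contact type in $V$ carries a closed characteristic.
\item Let $G:V\to\R$ be smooth, and let $I$ be a compact interval of regular values with $G^{-1}(I)$ compact and nonempty over each point of $I$. Then $G^{-1}(e)$ carries a periodic orbit for almost every $e\in I$.
\end{enumerate}
\end{theorem}

The hypersurface is not required to be invariant, to be of restricted contact type, or to bound a domain. For domains there is also a bound on the period.

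\begin{corollary}\label{cor:period}
Let $W$ be as in Theorem \ref{thm:main}. If a Liouville domain $(W',\lambda')$ of the same dimension embeds symplectically into $W$, then $\lambda'|_{\partial W'}$ has a closed Reeb orbit of period at most $\osc\mu$.
\end{corollary}

\subsubsection{Affine varieties and cotangent bundles}
\begin{corollary}\label{cor:examples}
\begin{enumerate}
\item Let $V$ be a connected smooth affine variety with a nontrivial algebraic $\C^*$-action. Give it the K\"ahler form of an equivariant closed embedding into a unitary representation. Then both conclusions of Theorem \ref{thm:weinstein} hold in $V$.
\item Let $N$ be a closed connected Riemannian manifold with a nontrivial isometric circle action. Let $\ell$ be the largest length of an orbit $t\mapsto t\cdot q$, $t\in[0,1]$. Then the unit disc cotangent bundle satisfies $c_{\mathrm{HZ}}(D^*N)\le2\ell$.
\end{enumerate}
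\end{corollary}

Part (1) includes all affine homogeneous spaces of connected reductive groups of positive dimension. It also includes the conic bundles $\{xy=f(z)\}$ over an arbitrary smooth affine variety, with $f^{-1}(0)$ smooth and reduced. There the action has weights $(1,-1)$ on $(x,y)$, so its moment map changes sign, and it has a fixed point over each zero of $f$. In part (2), finiteness of the capacity was known under various topological conditions on $N$ \cite{Ir2,FP,AFO}, and for the hypersurfaces enclosing the zero section the Weinstein conjecture goes back to \cite{HV}.

\begin{remark}
We do not prove the Weinstein conjecture in general. The argument needs the ambient manifold to be exact and convex, and it needs the action to be defined on all of $W$.
\end{remark}

\subsection{Organization and notation}
Suppose that $F$ has none of the orbits in Theorem \ref{thm:main}. Then the minimum of $F$ has less action than every other orbit that can appear as a limit, and Floer planes starting there cannot break. In Section \ref{s2} we use this to define integer counts. In Section \ref{s3} we twist a plane by the action and by its inverse, and prove that the two counts satisfy $n_+n_-=1$. In Section \ref{s4} we show that one of them vanishes, because its moduli space has a circle symmetry without fixed points. Section \ref{s5} concludes the proofs.

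The twisting is Seidel's construction \cite{Se}, and its rotation symmetry was studied by McDuff and Tolman \cite{MT}. Multiplying the classes of a loop and its inverse on a pair of pants is the idea behind \cite{Ir2}; see also \cite{BC}. The maximum principle below is of the kind used by Ritter \cite{Ri3}. The new step is to evaluate both classes at the minimum of $F$, where the product formula and the rotation symmetry contradict each other. We use no polyfold theory. In the exact setting, a large cyclic subgroup of $S^1$ can replace the equivariant multisections of \cite{Zh}.

Our conventions are as follows.
\begin{itemize}
\item The Hamiltonian vector field is defined by $\omega(X_K,\cdot)=-dK$.
\item The action of a loop $y:S^1\to\hW$ is $\cA_K(y)=\int_0^1K(y)\,dt-\int y^*\lambda$.
\item The circle action is $\psi_t$, its generator is $\zeta$, and $\lambda$ is an invariant Liouville form. We normalize $\mu=\lambda(\zeta)$, so that $X_\mu=\zeta$.
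\item The letter $\sigma$ denotes a sign $\pm1$.
\item We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$.
\end{itemize}

\section{Floer Planes with Twisted Points}\label{s2}
Throughout Sections \ref{s2}--\ref{s4} we assume that $F$ is a counterexample to Theorem \ref{thm:main}. We call a loop \emph{relevant} if it is contractible or freely homotopic to $t\mapsto\psi_{\pm t}(x)$. Thus $F$ has no nonconstant relevant orbit of period at most $1$.

\subsection{The Hamiltonian}
Let $Z$ be the Liouville vector field and let $\hW=W\cup([1,\infty)\times\partial W)$ be the completion, with radial coordinate $\rho$. The action extends to $\hW$ and preserves $\lambda$, $Z$ and $\rho$. Hence $Z\mu=\mu$, and $\mu$ Poisson commutes with $\rho$. We record three consequences.
\begin{itemize}
\item The function $\mu$ vanishes at every fixed point of the action.
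\item We have $\min_W\mu\le0\le\max_W\mu$, since the backward flow of $Z$ preserves $W$ and sends $\mu$ to zero.
\item On $\{\rho\ge1\}$ we have $\sigma\mu\le\rho\max_W(\sigma\mu)$ for both signs $\sigma$.
\end{itemize}
The fixed set of a nontrivial circle action on a connected manifold is nowhere dense. Therefore $\mu$ does not vanish identically on any open set. Fix an $S^1$-invariant compatible almost complex structure $J$ on $\hW$ with $d\rho\circ J=-\lambda$ on $\{\rho\ge1\}$.

We first put $F$ into a normal form. Compose it with a function of slope in $[0,1]$ that is constant near $\min F$ and equals the identity outside a slightly larger neighborhood. This only slows down orbits. So we may assume that $F$ attains its minimum on an open set $U$, and still $\min F<-\osc\mu$.

Choose $x_0\in U$ with $\mu(x_0)\ne0$. Choose a Darboux ball in $U$ centered at $x_0$, whose coordinates are unitary for $J$ at $x_0$. Add to $F$ a function $h(|x|^2/2)$ supported in this ball, with $0\le h'<2\pi$ and $\varepsilon:=h'(0)>0$. Its nonconstant orbits have period greater than $1$. Now $F$ has a unique minimum point $x_0$, with Hessian $\varepsilon\cdot\mathrm{id}$. Write $F(x_0)=-B$, so that $B>\osc\mu$.

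Choose $\eta>0$ with $(\osc\mu+2\eta)(1+\eta)<B$, and set
\[
T_\sigma:=\max_W(\sigma\mu)+\eta,\qquad T:=T_++T_-,\qquad c_\sigma:=T_\sigma/T.
\]
Then $c_\sigma\in(0,1)$, $c_++c_-=1$ and $T(1+\eta)<B$. Let $w$ be a smooth convex function with $w(\rho)=0$ for $\rho\le1$ and $w'(\rho)=1$ for $\rho\ge1+\eta$. Extend $F$ by zero and define
\[
H:=F+Tw(\rho):\hW\to\R .
\]
We have $H\ge-B$, with equality only at $x_0$.

\begin{lemma}\label{lemma:lowest}
Let $c\in(0,1]$. The constant orbit $x_0$ of $cH$ is nondegenerate and has action $-cB$. Every other relevant $1$-periodic orbit of $cH$ has action greater than $-cB$.
\end{lemma}
\begin{proof}
Nondegeneracy follows from $0<c\varepsilon<2\pi$. A relevant orbit in $W$ is constant by assumption, and its action is the value of $cH$ there. An orbit outside $W$ lies in a level set of $\rho$, and its action is $cT(w-\rho w')\ge-cT(1+\eta)>-cB$.
\end{proof}

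\subsection{Moduli spaces}
\begin{definition}
A \emph{surface} is a Riemann surface $\Sigma$ of genus zero with the following data.
\begin{itemize}
\item There are finitely many cylindrical ends. Each is an \emph{input} $(-\infty,0]\times S^1$ or an \emph{output} $[0,\infty)\times S^1$, and each has a \emph{weight} $c\in(0,1]$.
\item There are finitely many \emph{twisted points}. Each has a sign $\sigma$ and a punctured neighborhood with holomorphic coordinates $(s,t)\in[1,\infty)\times S^1$, the point itself lying at $s=\infty$.
\end{itemize}
The complement of the twisted points is denoted $\Sigma^\circ$. A \emph{plane} is a surface with one input and no output.
\end{definition}

\begin{definition}\label{def:adm}
A form $K\in\Omega^1(\Sigma^\circ,C^\infty(\hW))$ is \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item Far out on an end of weight $c$ we have $K=cH\,dt$. Near a twisted point of sign $\sigma$ we have $K=\sigma\mu\,dt$.
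\item There are $\rho_0\geq 1$ and $a,b,f\in\Omega^1(\Sigma^\circ)$ such that, on $\{\rho\ge\rho_0\}$,
\[
K=\mu a+\rho b+f\qquad\text{and}\qquad \mu\,da+\rho\,db\le0 .
\]
\end{enumerate}
In a family of admissible forms, we require $\rho_0$ and the neighborhoods in (1) to be independent of the parameter.
\end{definition}

The admissible forms on a given surface form a convex set. Let $\cM(K)$ be the space of maps $u:\Sigma^\circ\to\hW$ with
\begin{equation}\label{eqn:floer}
(du-X_K)^{0,1}=0
\end{equation}
that converge to $x_0$ on every end, and for which
\[
v(s,t):=\psi_{-\sigma t}(u(s,t))
\]
extends smoothly over each twisted point of sign $\sigma$. Because $J$ is invariant, \eqref{eqn:floer} says near such a point that $v$ is $J$-holomorphic. So $u$ is a section of a bundle over $\Sigma$ with fiber $\hW$, and for analytic purposes a twisted point is an ordinary interior point.

In local holomorphic coordinates write $K=K_1\,ds+K_2\,dt$. Its curvature is
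\[
R_K=\big(\partial_sK_2-\partial_tK_1+\omega(X_{K_1},X_{K_2})\big)\,ds\wedge dt .
\]
The curvature has compact support in $\Sigma^\circ$. It is bounded above, because it equals $\mu\,da+\rho\,db+df$ on $\{\rho\ge\rho_0\}$. For a solution of \eqref{eqn:floer}, direct computation gives
\begin{equation}\label{eqn:density}
\tfrac12|du-X_K|^2\,\mathrm{dvol}=u^*\omega-d(u^*K)+R_K(u).
\end{equation}
Near a twisted point we have $u^*\lambda-u^*K=v^*\lambda$, so these points contribute no boundary term in Stokes' theorem. The energy of $u\in\cM(K)$ is therefore
\begin{equation}\label{eqn:energy}
E(u)=-\sum_{\text{inputs}}cB+\sum_{\text{outputs}}cB+\int_\Sigma R_K(u).
\end{equation}
If an end is truncated at a circle, its term is replaced by the action of $u$ on that circle, with a plus sign for inputs and a minus sign for outputs.

\subsection{Compactness}
\begin{lemma}\label{lemma:max}
Every $u\in\cM(K)$ has image in $W\cup\{\rho\le\rho_0\}$.
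\end{lemma}
\begin{proof}
On $\{\rho\ge\rho_0\}$ put $K_\infty=\mu a+\rho b$. There we have $d\rho(X_K)=0$ and $\lambda(X_K)=K_\infty$. Let $j$ be the complex structure of $\Sigma$. By \eqref{eqn:floer},
\[
d(\rho\circ u)\circ j=d\rho\circ J(du-X_K)=-u^*\lambda+u^*K_\infty .
\]
We differentiate and apply \eqref{eqn:density} to $K_\infty$. This gives
\[
-d\big(d(\rho\circ u)\circ j\big)=\tfrac12|du-X_K|^2\,\mathrm{dvol}-(\mu\,da+\rho\,db)(u)\ge0 .
\]
Near a twisted point $\rho\circ u=\rho\circ v$ is smooth. So $\rho\circ u$ is subharmonic on the open set where it exceeds $\rho_0$. That set is relatively compact in $\Sigma$, and the maximum principle shows that it is empty.
\end{proof}

Since $\omega$ is exact, there are no nonconstant $J$-holomorphic spheres. Hence solutions with bounded energy and image in a fixed compact set have bounded derivatives of all orders. We also use the following standard consequence \cite{Sa}. For such a solution on a half-infinite end, every sequence of circles going to infinity has a subsequence on which the solution converges to a $1$-periodic orbit.

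\begin{proposition}\label{prop:compact}
Let $\Sigma$ be a plane, and let $K_i\to K$ in a compact family of admissible forms. Every sequence $u_i\in\cM(K_i)$ has a subsequence converging to an element of $\cM(K)$, without breaking at the input.
\end{proposition}
\begin{proof}
The energies are bounded by \eqref{eqn:energy} and the images are bounded by Lemma \ref{lemma:max}. So a subsequence converges in $C^\infty_{\mathrm{loc}}(\Sigma)$ to a solution $u$.

Let $c$ be the weight of the input. For $s\ll0$ the action $\cA_{cH}(u_i(s,\cdot))$ is nonincreasing in $s$, and it tends to $-cB$ as $s\to-\infty$. Hence $\cA_{cH}(u(s,\cdot))\le-cB$. The limiting orbits of $u$ at the input are thus contractible and have action at most $-cB$. By Lemma \ref{lemma:lowest} they all equal $x_0$, so $u\in\cM(K)$.

The energy of $u_i$ on $\{s\le s_0\}$ converges to $-cB-\cA_{cH}(u(s_0,\cdot))$, which tends to zero as $s_0\to-\infty$. So any limit of translates $u_i(\cdot+s_i,\cdot)$ with $s_i\to-\infty$ has zero energy and action $-cB$. Such a limit is the constant $x_0$. It follows that $u_i\to u$ uniformly on the end. Exponential decay at the nondegenerate orbit $x_0$ upgrades this to convergence in the Sobolev norms of the Fredholm problem.
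\end{proof}

\subsection{Counts}
We use the following standard facts about \eqref{eqn:floer} at nondegenerate asymptotic orbits. References are \cite{Sa,Sch,Ri1} for the analysis, \cite{FH} for orientations, and \cite[Chapter 8]{MS} for sections of fibrations.
\begin{enumerate}
\item[(F1)] The linearization $D_u$ is Fredholm, and its index is additive under gluing of ends. We call $u$ \emph{regular} if $D_u$ is surjective, and $K$ \emph{regular} if every $u\in\cM(K)$ is.
\item[(F2)] The asymptotic operators at $x_0$ are complex linear. Deforming $D_u$ to a complex linear operator with the same asymptotics therefore orients $\det D_u$ canonically. These orientations are compatible with gluing and with complex linear isomorphisms of the data. A regular solution of index $0$ thus has a sign, which is $+1$ if $D_u$ is complex linear.
\item[(F3)] Suppose that surfaces are glued along ends of equal weight, with neck length $L$. For large $L$, every matching tuple of regular index $0$ solutions glues to a regular index $0$ solution, whose sign is the product of the signs. Every sequence of solutions that converges to the tuple as $L\to\infty$ eventually consists of these glued solutions.
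\end{enumerate}

We recall how regularity is achieved,t in a form that adapts to Section \ref{s4}. Let $\Sigma$ be a plane, and perturb $K$ by forms $k$ with compact support in $\Sigma^\circ\times\hW$. This preserves admissibility. Along a solution $u$, the variation of \eqref{eqn:floer} is $-(X_k(z,u(z)))^{0,1}$. It can be given any value at a point $z$, with support arbitrarily close to $z$. Hence no nonzero element of the cokernel of $D_u$ annihilates all these variations. Since $\cM(K)$ is compact, a finite dimensional space of perturbations spans all the cokernels. By Proposition \ref{prop:compact} and Sard's theorem, almost every small perturbation in that space is regular. The same argument works for paths of forms.

For a regular $K$ on a plane, let $n(K)\in\Z$ be the signed count of the index $0$ elements of $\cM(K)$. Any two regular forms are joined by a linear path of admissible forms. After a perturbation this path gives a compact oriented cobordism, by Proposition \ref{prop:compact}. So $n(K)$ depends only on the plane, and we denote it by $n(\Sigma)$.

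\begin{proposition}\label{prop:one}
If the plane $\Sigma$ has no twisted points, then $n(\Sigma)=1$.
\end{proposition}
\begin{proof}
Let $c$ be the weight of the input. Take $K=(1-\chi(s+1))\,cH\,dt$ on the input end, and $K=0$ elsewhere. This form is admissible. Since $H\ge-B$, formula \eqref{eqn:energy} gives
\[
E(u)=-cB-\int\chi'(s+1)\,cH(u)\,ds\,dt\le0 .
\]
So $du=X_K$, and $u$ is the constant map $x_0$.

The linearization at this solution is complex linear. It is the Floer operator on $T_{x_0}\hW$ with $H$ replaced by $\frac\varepsilon2|\xi|^2$, and the same energy identity shows that its kernel is zero. To compute its index we may take $\Sigma=(\R\times S^1)\cup\{s=+\infty\}$. The operator is then $\partial_s+i\partial_t+(1-\chi(s+1))c\varepsilon$. Its Fourier modes $e^{2\pi ikt}$ decay at $-\infty$ exactly when $k\ge1$, and extend over $+\infty$ exactly when $k\le0$. So the index is $0$. The solution is regular and has sign $+1$.
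\end{proof}

\section{The Product Formula}\label{s3}
For $\sigma=\pm1$, let $C_\sigma=(\R\times S^1)\cup\{s=+\infty\}$ be the plane whose input has weight $c_\sigma$ and whose point at $s=+\infty$ is twisted with sign $\sigma$. Put $n_\sigma:=n(C_\sigma)$. For $0<\tau\le1$ define
\begin{equation}\label{eqn:cap}
K^\tau_\sigma:=H_s\,dt,\qquad H_s:=\big(1-\chi(s/\tau)\big)\,c_\sigma H+\chi(s/\tau)\,\sigma\mu .
\end{equation}
At infinity, $c_\sigma H$ equals $T_\sigma\rho$ up to a constant, and $\sigma\mu\le T_\sigma\rho$. Hence $K^\tau_\sigma$ is admissible. The goal of this section is the following.

\begin{theorem}\label{thm:product}
We have $n_+\,n_-=1$.
\end{theorem}

Let $P$ be a pair of pants with one input of weight $1$ and two outputs of weights $c_+$ and $c_-$. Since $c_++c_-=1$, there is a closed $1$-form $\beta$ on $P$ that equals $dt$ on the input and $c_\sigma\,dt$ on the two outputs. The form $K_P:=H\beta$ is admissible and has zero curvature.

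\begin{lemma}\label{lemma:pants}
The space $\cM(K_P)$ consists of the constant map $x_0$. This solution is regular, of index $0$ and of sign $+1$.
\end{lemma}
\begin{proof}
By \eqref{eqn:energy} every solution has zero energy. So it satisfies $du=X_H\otimes\beta$, and $H$ is constant along it. It therefore equals $x_0$.

The linearization is complex linear. By the linear version of the energy identity, an element $\xi$ of its kernel satisfies $d\xi=\varepsilon J\xi\otimes\beta$. Thus $|\xi|$ is constant, and $\xi=0$ because it decays. Finally, glue untwisted planes to the two outputs. The result is an untwisted plane. The operators on these three planes have index $0$ by the proof of Proposition \ref{prop:one}, so the operator on $P$ has index $0$ by (F1).
\end{proof}

Choose regular forms $K_\pm$ on $C_\pm$. Glue them to $(P,K_P)$ with necks of length $L$. This gives a plane $\Sigma_L$ with two twisted points $z_\pm$ of opposite signs, and an admissible form $K_L$ on it. We compute $n(\Sigma_L)$ in two ways.

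\begin{lemma}\label{lemma:gauge}
We have $n(\Sigma_L)=1$.
\end{lemma}
\begin{proof}
The two signs add up to zero. Hence there is a smooth map $g:\Sigma_L\setminus\{z_\pm\}\to S^1$ that equals $\sigma t$ near $z_\sigma$ and vanishes on the input end. For an admissible form $K$, set
\[
u':=\psi_{-g}(u),\qquad K':=(K-\mu\,dg)\circ\psi_g .
\]
Then $du'-X_{K'}=d\psi_{-g}(du-X_K)$. The form $K'$ vanishes near $z_\pm$ and agrees with $K$ on the input. At infinity it equals $\mu(a-dg)+\rho b+f$, and $dg$ is closed. So $K'$ is admissible on the plane obtained from $\Sigma_L$ by forgetting the twisted points.

Since $J$ is invariant, $u\mapsto u'$ is a bijection $\cM(K)\to\cM(K')$. The linearizations are identified by the complex linear map $d\psi_{-g}$. The bijection therefore preserves regularity, indices and signs, and Proposition \ref{prop:one} applies.
\end{proof}

\begin{lemma}\label{lemma:neck}
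Let $L_i\to\infty$ and $u_i\in\cM(K_{L_i})$. A subsequence converges to a triple $(x_0,u_+,u_-)$, where $x_0$ is the constant solution on $P$ and $u_\pm\in\cM(K_\pm)$. No further breaking occurs.
\end{lemma}
\begin{proof}
The curvature of $K_L$ is supported in fixed compact subsets of the two caps, and $\rho_0$ does not depend on $L$. So the energies and the images of the $u_i$ are uniformly bounded. Passing to a subsequence, we obtain $C^\infty_{\mathrm{loc}}$ limits $u_\sigma$ on $C_\sigma$.

Fix $s\ll0$, and cut $\Sigma_{L_i}$ along the circles $\{s\}\times S^1$ of both caps. Let $P_{i,s}$ be the piece that contains the pair of pants. The curvature vanishes on this piece, so
\begin{equation}\label{eqn:cut}
0\le\lim_{i\to\infty}E(u_i|_{P_{i,s}})=-B-\cA_{c_+H}(u_+(s,\cdot))-\cA_{c_-H}(u_-(s,\cdot)).
\end{equation}
Let $y_\sigma$ be any limiting orbit of $u_\sigma$ at its input. The twisted point shows that $y_\sigma$ is homotopic to an orbit of $t\mapsto\psi_{\sigma t}$, so $y_\sigma$ is relevant. By Lemma \ref{lemma:lowest} its action is at least $-c_\sigma B$. By \eqref{eqn:cut} and the monotonicity of the action, the two actions add up to at most $-B$. As $c_++c_-=1$, both bounds are equalities, and $y_+=y_-=x_0$. Thus $u_\sigma\in\cM(K_\sigma)$.

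The right side of \eqref{eqn:cut} now tends to zero as $s\to-\infty$. Hence every limit of translates of $u_i$ along the input, or along the interior of a neck, has zero energy and the least possible action. By Lemma \ref{lemma:lowest} it is the constant $x_0$. The limit on $P$ is then constant by Lemma \ref{lemma:pants}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Apply Lemma \ref{lemma:neck} to a sequence of index $0$ solutions. By (F1) and Lemma \ref{lemma:pants}, the limit satisfies $\ind D_{u_+}+\ind D_{u_-}=0$. Both indices are nonnegative because $K_\pm$ are regular, so both vanish.

By (F3), for large $L$ the index $0$ elements of $\cM(K_L)$ are regular and correspond bijectively to the pairs $(u_+,u_-)$ of index $0$ solutions. The signs multiply. By Proposition \ref{prop:compact}, a small regular perturbation of $K_L$ does not change this count. Hence $n(\Sigma_L)=n_+n_-$, and Lemma \ref{lemma:gauge} finishes the proof.
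\end{proof}

\section{Equivariant Transversality and Vanishing}\label{s4}
Recall that $\mu(x_0)\ne0$. In this section $\sigma$ is the sign for which $\sigma\mu(x_0)<0$.

\begin{theorem}\label{thm:vanish}
We have $n_\sigma=0$.
\end{theorem}

The form $K^\tau_\sigma$ in \eqref{eqn:cap} does not depend on $t$. So $\theta\in S^1$ acts on $\cM(K^\tau_\sigma)$ by
\[
(\theta\cdot u)(s,t)=u(s,t+\theta).
\]
The condition at the twisted point is preserved, since $v(s,t)$ is replaced by $\psi_{\sigma\theta}(v(s,t+\theta))$. Near that point the symmetry thus rotates the domain and the target at the same time.

\subsection{The fixed locus}
\begin{lemma}\label{lemma:nofix}
If $\tau$ is small, the circle action on $\cM(K^\tau_\sigma)$ has no fixed point.
\end{lemma}
\begin{proof}
A fixed solution does not depend on $t$. It satisfies $u'(s)=-\nabla H_s(u(s))$, and $u(s)\to x_0$ as $s\to-\infty$. For $s\le0$ we have $H_s=c_\sigma H$. This function is nonincreasing along $u$ and has its unique minimum at $x_0$. Hence $u(s)=x_0$ for all $s\le0$.

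Near $x_0$ the gradients $\nabla H_s$ are bounded independently of $s$ and $\tau$. So for small $\tau$ the point $u(\tau)$ is close to $x_0$, and $\sigma\mu(u(\tau))<0$. For $s\ge\tau$ the path $u$ is a negative gradient line of $\sigma\mu$, and therefore
\[
\sigma\mu(u(s))\le\sigma\mu(u(\tau))<0 .
\]

On the other hand, $\psi_{-\sigma t}(u(s))$ converges as $s\to+\infty$ to a point $x_\infty$ that does not depend on $t$. Thus $u(s)\to x_\infty$, and $x_\infty$ is fixed by the action. So $\mu(x_\infty)=0$, which is a contradiction.
\end{proof}

Fix such a $\tau$ and write $K=K^\tau_\sigma$.

\begin{lemma}\label{lemma:free}
For every sufficiently large prime $p$, the subgroup $\Z/p\subset S^1$ acts freely on $\cM(K)$.
\end{lemma}
\begin{proof}
Otherwise there are primes $p_i\to\infty$ and solutions $u_i$ fixed by $\Z/p_i$. By Proposition \ref{prop:compact} a subsequence converges. The limit is fixed by $S^1$, contrary to Lemma \ref{lemma:nofix}.
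\end{proof}

\subsection{Equivariant perturbations}
\begin{proposition}\label{prop:equi}
Let $p$ be as in Lemma \ref{lemma:free}. There is a regular admissible form $\widetilde K$ on $C_\sigma$ that is invariant under $t\mapsto t+1/p$ and for which $\Z/p$ acts freely on $\cM(\widetilde K)$.
\end{proposition}
\begin{proof}
Let $u\in\cM(K)$ and $0<l<p$. The maps $u$ and $(l/p)\cdot u$ are distinct solutions of the same equation. By unique continuation \cite[Proposition 3.1]{FHS}, they do not agree on any open set. So there is an open dense set of points $z=(s,t)$ with
\[
u(s,t+l/p)\ne u(s,t)\qquad\text{for all }0<l<p .
\]
For such a point choose a small disc $D\ni z$, disjoint from its rotations, and a neighborhood $O$ of $u(D)$ that misses the images under $u$ of the other rotations of $D$. Let $k$ be a perturbation supported in $D\times O$, and let $\bar k$ be the sum of its $p$ rotations. Then $\bar k$ is invariant. Along $u$ the perturbations $\bar k$ and $k$ give the same variation of \eqref{eqn:floer}.

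An element of the cokernel of $D_u$ that annihilates all invariant variations therefore vanishes on an open dense set, and so it is zero. Since $\cM(K)$ is compact, a finite dimensional space of invariant perturbations spans all the cokernels. By Proposition \ref{prop:compact} and Sard's theorem, almost every small element of this space gives a regular form $\widetilde K$. If arbitrarily small invariant perturbations had $\Z/p$-fixed solutions, then by Proposition \ref{prop:compact} so would $K$. Hence the action on $\cM(\widetilde K)$ is free when the perturbation is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
Compute $n_\sigma$ with the form $\widetilde K$ of Proposition \ref{prop:equi}. Rotation by $l/p$ identifies the linearized operators at $u$ and at $(l/p)\cdot u$. The identification is complex linear, and this remains true at the twisted point, where it is composed with $d\psi_{\sigma l/p}$. By (F2) the two solutions have the same index and the same sign. The index $0$ solutions therefore fall into orbits of $p$ elements, with constant sign on each orbit. So $p$ divides $n_\sigma$. This holds for all large primes, and hence $n_\sigma=0$.
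\end{proof}

\section{Proofs of the Main Results}\label{s5}
\begin{proof}[Proof of Theorem \ref{thm:main}]
If $F$ were a counterexample, Theorem \ref{thm:product} would give $n_+n_-=1$, while Theorem \ref{thm:vanish} would show that one of the factors is zero. This proves the existence of the orbit. Inequality \eqref{eqn:main} follows from the definition of $c_{\mathrm{HZ}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weinstein}]
Under a finite cover, compact hypersurfaces lift to compact hypersurfaces and closed characteristics project to closed characteristics. So we may assume that $V$ itself is symmetric Liouville.

Let $Y\subset V$ be a compact hypersurface of contact type. The flow of a transverse Liouville field identifies a relatively compact neighborhood of $Y$ with $(-\delta,\delta)\times Y$, and it matches the characteristic foliations of the levels. This neighborhood lies in a Liouville domain $W$ with a nontrivial circle action. Let $F\le0$ be a compactly supported function of the first coordinate with $\min F<-\osc\mu$. Theorem \ref{thm:main} gives a nonconstant periodic orbit of $F$. It lies on a level $\{r\}\times Y$ and yields a closed characteristic of $Y$. This proves (1).

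For (2), Theorem \ref{thm:main} and the monotonicity of $c_{\mathrm{HZ}}$ show that every relatively compact open subset of $V$ has finite capacity. We apply the almost existence theorem of Hofer--Zehnder \cite{HZ}, in the form given by Macarini and Schlenk \cite{MSc}. It states that if a thickening $(-1,1)\times Y$ of a compact hypersurface has finite Hofer--Zehnder capacity, then almost every level $\{r\}\times Y$ carries a closed characteristic. The part of $G^{-1}(I)$ over the interior of $I$ is a finite union of such thickenings.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:period}]
Suppose that no closed Reeb orbit has period at most $\osc\mu$. The set of periods is closed, so there is $A>\osc\mu$ such that none has period at most $A$. The backward Liouville flow embeds $(0,1]\times\partial W'$ into $W'$, with $\lambda'=r\,\lambda'|_{\partial W'}$. Choose a function $F(r)$ that is constant near $r=0$, vanishes near $r=1$, has $0\le F'\le A$ and satisfies $\min F<-\osc\mu$. Extend it to $W$ as a locally constant function. It has no nonconstant orbit of period at most $1$, contrary to Theorem \ref{thm:main}.
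\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
In case (1), the function $|z|^2$ of the representation restricts to an $S^1$-invariant exhausting strictly plurisubharmonic function on $V$. The connected components of its regular sublevel sets are invariant Liouville domains, and every compact subset of $V$ lies in the interior of one of them. The circle acts nontrivially on $V$ because it is Zariski dense in $\C^*$. Its fixed set is nowhere dense, so it acts nontrivially on each of these domains. Thus $V$ is symmetric Liouville.

In case (2), let $\zeta_N$ generate the action on $N$. The lifted action preserves $D^*N$ and has moment map $\mu(q,p)=p(\zeta_N(q))$. Hence $\osc\mu=2\max_N|\zeta_N|=2\ell$, and \eqref{eqn:main} gives the claim.
\end{proof}

\end{document}
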